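\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\mathrm{Re\,}}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem*{fact}{\bf Invariance of the virtual count}

\title{The Weinstein conjecture for links of isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the Weinstein conjecture, in its strong form, for the link of every isolated complex singularity in every dimension. No assumption is made on the first Chern class or on the first Betti number of the link.
\end{abstract}

\section*{Introduction}

The purpose of this paper is to find closed Reeb orbits on all Milnor fillable contact manifolds. Let $(V,0)\subset(\C^N,0)$ be an irreducible germ of a complex analytic set of dimension $n\geq 2$ which is smooth away from the origin. Its link is the intersection $Y$ of $V$ with a small sphere about the origin. The complex tangencies form a contact structure $\xi$ on $Y$, whose isomorphism class depends only on the germ (see \cite{var80,cnp06}), and the contact manifolds which arise in this way are called Milnor fillable. We show that \emph{every contact form for $(Y,\xi)$ has a closed Reeb orbit}. More precisely, there is a non-empty finite collection of closed orbits whose total homology class vanishes. The first statement is the conjecture of A.\ Weinstein \cite{wei79} for these manifolds, and the second one is the strengthening proposed by C.\ Abbas, K.\ Cieliebak and H.\ Hofer \cite{ach05}.

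When $V$ is smooth, the existence of a closed orbit is a theorem of P.\ Rabinowitz \cite{rab78}. When $n=2$, it follows from C.\ Taubes' proof of the Weinstein conjecture in dimension three \cite{tau07} (see also \cite[Section 1.2]{hut26}). In higher dimensions the conjecture is open in general. H.\ Hofer and C.\ Viterbo \cite{hv92} showed how to obtain closed orbits on a hypersurface from holomorphic spheres which cross it, and G.\ Liu and G.\ Tian \cite{lt00} recast this method in terms of Gromov--Witten invariants. It applies to the cone over a projective manifold, where a circle action allows one to compactify large pieces of the symplectization to a sphere bundle. A general singularity has no such action.

The closest earlier result is due to M.\ McLean \cite{mcl16}. He considers normal singularities for which $c_1(\xi)$ is torsion and $H^1(Y;\Q)=0$, and he relates the minimal discrepancy to the Conley--Zehnder indices of closed orbits. His theorem implies the Weinstein conjecture for the links of these singularities. We take the general strategy from his paper: one resolves the singularity, closes up to spheres the normal discs over a small open subset of one exceptional divisor, and counts these spheres in the resulting open manifold while its symplectic form is being dilated.

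In \cite{mcl16} the divisor is selected by its discrepancy. For an arbitrary singularity neither discrepancies nor rational Conley--Zehnder indices are available in this form, and we work with the action instead. We select the divisor which has the least multiplicity $w$ in an ideal whose blow-up is the resolution. By means of a K\"ahler metric with cone singularities, we construct contact forms all of whose periods are at least $w-\delta$, with $\delta$ arbitrarily small (Proposition \ref{periods}). A sphere which crosses a long neck over such a form is left with too little area to escape from the open manifold, whatever the almost complex structure below the neck is (Proposition \ref{confine}). Hence a second neck, over an arbitrary contact form, can be placed below the first one. This gives Theorem \ref{main}, which also contains an almost sharp bound on the periods.

Since a resolution need not be semipositive, we use the deformation invariance of virtual counts of genus zero curves, in the form which is stated in Section \ref{orbits}. The other analytic tools are Gromov compactness and the monotonicity of area.

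\section{A class of contact forms near the exceptional divisor of a resolution}
\label{forms}

We set $d^c=\frac{i}{4\pi}(\bar\partial-\partial)$. Thus $d^c\log|z|^2=\frac{1}{2\pi}\,d\arg z$ on $\C\setminus\{0\}$, and the disc $\{|z|^2<b\}$ has area $b$ with respect to $dd^c|z|^2$.

By H.\ Hironaka's theorem \cite{hir64}, there is an ideal $(f_0,\dots,f_m)$ with zero set $\{0\}$ whose blow-up
\[
\widetilde V\subset V\times\C\mathbb{P}^m
\]
is smooth, such that the fiber $E=E_1\cup\dots\cup E_r$ over the origin is a divisor with simple normal crossings and the pull-back of the maximal ideal is locally principal. We identify $\widetilde V\setminus E$ with $V\setminus\{0\}$ and we denote by $x$ the coordinate of $\C^N$. By shrinking $V$, we may assume that $\widetilde V$ is relatively compact in a larger representative, on which all our data are defined. Consider the function
\[
\varphi=\log\sum_{j=0}^m|f_j|^2+|x|^2
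\]
on $\widetilde V\setminus E$. The form $dd^c\varphi$ extends to a K\"ahler form $\omega_0$ on $\widetilde V$, namely the restriction of the product form of $\C^N\times\C\mathbb{P}^m$.

An \emph{adapted chart} is a small coordinate polydisc centered at a point of $E$ in which, after renumbering the components, $E_i=\{z_i=0\}$ for $1\leq i\leq k$, while the other components do not meet its closure. In such a chart
\begin{equation}
\label{poles}
\varphi=\sum_{i=1}^k w_i\log|z_i|^2+\mbox{smooth},\qquad
\log|x|^2=\sum_{i=1}^k m_i\log|z_i|^2+\mbox{smooth},
\end{equation}
where $w_i$ and $m_i$ are positive integers which depend only on the component $E_i$. We set
\[
w:=\min\{w_1,\dots,w_r\},
\]
and we fix a component $E_*$ at which this minimum is achieved, together with a point $p\in E_*$ which lies on no other component.

It is convenient to normalize $\varphi$ near $p$. Choose coordinates $z=(z_1,z')\in\C\times\C^{n-1}$ centered at $p$ such that $E_*=\{z_1=0\}$ and
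\[
\varphi=w\log|z_1|^2+2\,\re h(z)+|z_1|^2+|z'|^2+O(|z|^3),
\]
with $h$ holomorphic. Replacing $z_1$ by $z_1e^{h/w}$ removes the pluriharmonic term. The smooth remainder $O(|z|^3)$ can be cut off near $p$ by a $C^2$-small change of $\varphi$, which keeps $\omega_0$ K\"ahler and preserves (\ref{poles}). Therefore, we may assume that near $p$
\[
\varphi=w\log|z_1|^2+\lambda|z_1|^2+|z'|^2,\qquad\lambda>0.
\]

Let $s_i$ be the canonical section of $\mathcal{O}(E_i)$ and set $t_i=\log\|s_i\|^2$. We choose the Hermitian metrics so that near $p$ we have $t_i=\log|z_1|^2$ for $E_i=E_*$ and $t_i=0$ for the other components. The forms $dd^ct_i$ extend smoothly over $E$, and for a convex function $g$ we have
\[
dd^c g(t_i)=g''(t_i)\,dt_i\wedge d^ct_i+g'(t_i)\,dd^ct_i\geq g'(t_i)\,dd^ct_i .
\]
Let $M$ be a common upper bound for the functions $e^{t_i/2}$. Then we can fix $\kappa>0$ so small that
\begin{equation}
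\label{positive}
dd^c\Bigl(\varphi+\kappa\sum_{i=1}^r g(t_i)\Bigr)\geq\frac12\,\omega_0\qquad\mbox{on }\widetilde V\setminus E
\end{equation}
for every smooth convex $g$ such that $0\leq g'(t_i)\leq M$ for all $i$. In particular, the function
\[
\Phi:=\varphi+\kappa\sum_{i=1}^r e^{t_i/2}
\]
is strictly plurisubharmonic on $\widetilde V\setminus E$. It is the usual model potential for a K\"ahler metric with cone angle $\pi$ along $E$ (see \cite{don12}). For large $T$ we set
\[
W_T:=E\cup\{\Phi\leq-T\},\qquad Y_T:=\{\Phi=-T\},\qquad\alpha_T:=d^c\Phi|_{Y_T}.
\]
The sets $W_T$ form a basis of compact neighborhoods of $E$.

\begin{prop}
\label{link}
If $T$ is large, then $\Phi$ has no critical points in $W_T\setminus E$, the form $\alpha_T$ is a contact form, and $(Y_T,\ker\alpha_T)$ is contactomorphic to the link of $V$.
\end{prop}

\begin{proof}
Set $\Phi_\tau=(1-\tau)\Phi+\tau\log|x|^2$ for $\tau\in[0,1]$. By (\ref{poles}), in an adapted chart the derivative of $\Phi_\tau$ along the radial vector field of the variables $z_1,\dots,z_k$ equals
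\[
2\sum_{i=1}^k\bigl((1-\tau)w_i+\tau m_i\bigr)+O(|z|),
\]
which is positive near the center. Hence there is a neighborhood of $E$ in which no $\Phi_\tau$ has critical points, and for large $T$ the sets $\{\Phi_\tau=-T\}$ form a smooth family of closed hypersurfaces. For $\tau<1$ they are strictly pseudoconvex because $\Phi_\tau$ is strictly plurisubharmonic, and for $\tau=1$ we obtain the link. The conclusion follows from Gray's theorem.
\end{proof}

The reason for introducing the conical term in $\Phi$ is the following estimate, whose proof we postpone to Section \ref{proofperiods}.

\begin{prop}
\label{periods}
Let $\delta>0$. If $T$ is large enough, every closed Reeb orbit of $\alpha_T$ has period at least $w-\delta$.
\end{prop}

Once $T$ has been chosen, the cone singularities can be smoothed inside $W_T$. Let $t_0$ be so negative that $e^{t_0/2}\leq M$ and all the sets $\{t_i\leq t_0\}$ lie in the interior of $W_T$. Let $g$ be a smooth convex function which is constant near $-\infty$ and equals $e^{t/2}$ for $t\geq t_0$, and set
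\begin{equation}
\label{smoothing}
\theta:=d^c\Bigl(\varphi+\kappa\sum_{i=1}^r g(t_i)\Bigr),\qquad\omega:=d\theta .
\end{equation}
By (\ref{positive}), $\omega$ extends to a K\"ahler form on $\widetilde V$. Near $Y_T$ and outside $W_T$ we have $\theta=d^c\Phi$, so the Liouville vector field of $\theta$ is a positive multiple of the gradient of $\Phi$ there. Thus $(W_T,\omega)$ is a strong filling of $(Y_T,\alpha_T)$. If $u$ is a smooth map from a compact oriented surface $\Sigma$ to $\widetilde V$ whose boundary values avoid $E$, then (\ref{poles}) and the Poincar\'e--Lelong formula give
\begin{equation}
\label{residue}
\int_\Sigma u^*\omega=\int_{\partial\Sigma}u^*\theta-\sum_{i=1}^r w_i\,(u\cdot E_i).
\end{equation}

\section{Holomorphic curves which cross a long neck}
\label{necks}

In this section we recall why holomorphic curves which cross long pieces of a symplectization produce closed orbits. This principle goes back to H.\ Hofer \cite{hof93} (see also \cite{behwz03}). We give a direct proof of a version which needs no assumption on the contact form or on the topology of the curves.

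Let $\alpha$ be a contact form on a closed manifold $Y$, with Reeb vector field $R_\alpha$. An almost complex structure $J$ on $\R\times Y$ is \emph{cylindrical} for $\alpha$ if it is invariant under translations in the first coordinate $s$, it maps $\partial_s$ to $R_\alpha$, and it restricts to a $d\alpha$-compatible complex structure on $\ker\alpha$. Such a $J$ is compatible with $d(e^s\alpha)$. In this section lengths and areas refer to the translation invariant metric $(ds\wedge\alpha+d\alpha)(\cdot,J\cdot)$.

A \emph{crossing curve of length $S$} is a proper $J$-holomorphic map $u:\Sigma\rightarrow I\times Y$, where $I$ is an open interval of length $S$ and $\Sigma$ is a Riemann surface without boundary, such that $u$ is non-constant on each component of $\Sigma$ and its image meets every level $\{s\}\times Y$, $s\in I$. If $s$ is a regular value of the first component of $u$, the \emph{slice} $\Gamma_s=u^{-1}(\{s\}\times Y)$ is a finite union of circles, which we orient as the boundary of the part below it. We set
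\[
\ell(s):=\int_{\Gamma_s}u^*\alpha .
\]
The form $u^*\alpha$ is positive on $\Gamma_s$. Hence each component of $\Gamma_s$ can be parametrized so that its image $\gamma$ in $Y$ satisfies
\[
\gamma'=R_\alpha(\gamma)+e,\qquad e\in\ker\alpha,
\]
and $\ell(s)$ is the sum of the periods of these loops. Along $\gamma$, the tangent plane of the curve has the positive basis $-J\gamma'=\partial_s-Je$, $\gamma'$. On this basis $ds\wedge\alpha$ takes the value $1$ and $d\alpha$ takes the value $|e|^2$. By the theorems of Stokes and Fubini, for regular values $s_0<s_1$ we have
\begin{equation}
\label{growth}
\ell(s_1)-\ell(s_0)=\int_{u^{-1}([s_0,s_1]\times Y)}u^*d\alpha\geq\int_{s_0}^{s_1}\Bigl(\int_{\Gamma_s}|e|^2\,dt\Bigr)ds .
\end{equation}
In particular, $\ell$ is non-decreasing. All the slices of $u$ define the same class in $H_1(Y;\Z)$.

\begin{lem}
\label{neck}
Fix $\alpha$, $J$ and $L>0$. Let $u_\nu$ be crossing curves whose lengths tend to infinity and which satisfy $\ell\leq L$. Then $\alpha$ has a non-empty finite collection of closed Reeb orbits whose total period is at most $L$, and whose total homology class is the class of the slices of $u_\nu$ for infinitely many $\nu$.
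\end{lem}

\begin{proof}
Let $u$ be one of these curves. We may assume that $I=\,]0,S[$ with $S>3$. Choose regular values $s_0\in\,]0,1[$ and $s_1\in\,]2,3[$. The area of $u$ between these levels equals
\[
\int_{s_0}^{s_1}\ell(s)\,ds+\ell(s_1)-\ell(s_0)\leq 4\,\ell(s_1).
\]
Since $u$ passes through a point at level $3/2$, the monotonicity lemma bounds this area from below. Therefore $\ell\geq c$ on $]3,S[$, where $c>0$ depends only on $\alpha$ and $J$. By (\ref{growth}) and by the Cauchy--Schwarz inequality, there is a regular value $s\in\,]3,S[$ such that
\[
c\leq\ell(s)\leq L,\qquad\int_{\Gamma_s}|e|^2\,dt\leq\frac{L}{S-3},\qquad\int_{\Gamma_s}|e|\,dt\leq\eta:=\frac{L}{\sqrt{S-3}} .
\]

Cover $Y$ by finitely many contractible flow boxes, each carrying a function $h$ with $dh(R_\alpha)=1$ and $|dh|\leq C$. Let $\rho>0$ be such that every loop of length at most $2\rho$ lies in one of them, and assume $S$ to be so large that $\eta\leq\rho$ and $C\eta<c$. A component $\gamma$ of $\Gamma_s$ of period $\tau\leq\rho$ has length at most $2\rho$. Hence it is contractible and
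\[
0=\int_\gamma dh\geq\tau-C\int_\gamma|e|\,dt .
\]
The periods of all these components add up to at most $C\eta<c$. It follows that the components of period larger than $\rho$ form a non-empty collection of at most $L/\rho$ loops, which represents the class of $\Gamma_s$.

We apply this to each $u_\nu$ and pass to a subsequence along which the number of these loops is constant and their periods converge. The loops are bounded in $W^{1,2}$ and $\gamma'-R_\alpha(\gamma)$ tends to zero in $L^2$. A further subsequence converges uniformly to closed Reeb orbits, which have the required properties.
\end{proof}

\section{The capped filling}
\label{capped}

In this section we close up the normal discs of $E_*$ near $p$, following the idea of \cite{mcl16}, and we show that holomorphic spheres in the resulting homology class stay in a compact set.

Choose $b>0$ and $r_0>0$ so small that the normalizations of Section \ref{forms} hold on a neighborhood of the closure of $D\times B$, where
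\[
D=\{|z_1|<r_0\},\qquad B=\{|z'|^2<2b\}.
\]
On this set we have
\[
d^c\Phi=\frac{\mu}{2\pi}\,d\arg z_1+d^c|z'|^2,\qquad\mu=w+\lambda|z_1|^2+\frac{\kappa}{2}|z_1| .
\]
The area of $D$ is $a:=\lambda r_0^2+\kappa r_0/2$. It can be made as small as we like, and we assume that $a<b$. The function
\[
\zeta=\sqrt{w+a-\mu}\;\frac{\bar z_1}{|z_1|}
\]
maps $D\setminus\{0\}$ diffeomorphically onto $\{0<|\zeta|^2<a\}$, and it transforms the area form into the standard one of the $\zeta$-plane. By adding the point $\zeta=0$, which we call $\infty$, we obtain a sphere $F=D\cup\{\infty\}$ of area $a$.

Let $U$ be an open neighborhood of $E$ in $\widetilde V$ which meets $D\times B$ only where $|z_1|<r_0/2$. We define
\[
X:=U\cup(F\times B),
\]
where the two pieces are glued along $U\cap(D\times B)$. By the condition on $U$, the graph of the gluing map is closed in $U\times(F\times B)$, so $X$ is a Hausdorff manifold. It is not compact. The form $dd^c\Phi$ defines a symplectic form on $X\setminus E$. We set
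\[
q:=(\infty,0),\qquad A:=[F\times\{0\}]\in H_2(X;\Z).
\]
The class $A$ has intersection number $1$ with $E_*$ and $0$ with the other components of $E$.

We now make some choices, whose order is important.

\begin{enumerate}
\item Let $B'=\{|z'|^2<b\}$ and let $K$ be a compact neighborhood of $E\cup(F\times\overline{B'})$ in $X$. Let $O$ be an open neighborhood of $\partial K$ whose closure is compact and disjoint from $E\cup(F\times\overline{B'})$. Fix a compatible almost complex structure $J_O$ near $\overline O$. By monotonicity, there is $\hbar>0$ such that every non-constant proper $J_O$-holomorphic curve in $O$ which meets $\partial K$ has area at least $\hbar$.

\item Fix $\delta>0$ smaller than $a$, $w/2$ and $\hbar/3$, and consider the ball
\[
P:=\{|\zeta|^2+|z'|^2<a-\delta\}\subset F\times B'.
\]
Its center is $q$, and its closure is disjoint from $E$ and from $\overline O$. Let $J_P$ be the standard complex structure in the coordinates $(\zeta,z')$.

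\item Fix $T$ so large that the conclusions of Propositions \ref{link} and \ref{periods} hold and that $W:=W_T$ is contained in $U$ and in the interior of $K$, and is disjoint from $\overline P\cup\overline O$. We write $Y=Y_T$ and $\alpha_0=\alpha_T$. The smoothing (\ref{smoothing}) changes our form only in the interior of $W$ and gives a symplectic form $\omega$ on $X$. On $F\times B$ it is still a product form, $F$ still has area $a$, and $c_1(A)=2$.

\item Fix a cylindrical almost complex structure $J_0$ for $\alpha_0$. Since all the periods of $\alpha_0$ are at least $w-\delta$, Lemma \ref{neck} gives $S_0>0$ such that every $J_0$-holomorphic crossing curve of length $S_0$ satisfies
\begin{equation}
\label{threshold}
\sup\ell>w-2\delta .
\end{equation}
\end{enumerate}

The Liouville flow identifies a neighborhood of $Y$ in $X$, which we take to be disjoint from $\overline P\cup\overline O$, with a neighborhood of $\{0\}\times Y$ in $(\R\times Y,d(e^s\alpha_0))$. For $R\geq0$ we cut $X$ along $Y$ and insert a neck:
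\[
(X_R,\omega_R):=(W,e^{-R}\omega)\cup\bigl([-R,0]\times Y,d(e^s\alpha_0)\bigr)\cup(X\setminus\mathrm{int}\,W,\omega).
\]
By stretching a collar of $Y$, we identify $X_R$ with $X$ through diffeomorphisms which depend smoothly on $R$. In this way $A$, $q$, $K$, $O$ and $P$ make sense in $X_R$.

The graph of a function $Y\rightarrow\,]-R,0[$ divides $X_R$ into an inner part, which contains $E$, and an outer part. Let $u$ be a smooth map from a closed oriented surface which represents $A$ and is transverse to this graph. Let $\Gamma$ be the preimage of the graph, oriented as the boundary of the preimage of the inner part. Then
\begin{equation}
\label{areas}
\int_{\mathrm{inner}}u^*\omega_R=\int_\Gamma u^*(e^s\alpha_0)-e^{-R}w,\qquad
\int_{\mathrm{outer}}u^*\omega_R=w+a-\int_\Gamma u^*(e^s\alpha_0).
\end{equation}
Indeed, the first identity follows from (\ref{residue}). For the second one it is enough to check that $\omega_R(A)=w+a-e^{-R}w$. The sphere $F\times\{0\}$ meets $W$ in a disc of some area $a'$, and by (\ref{residue}) the integral of $\alpha_0$ over the boundary of this disc is $w+a'$. By inserting the cylinder over this circle, we get
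\[
\omega_R(A)=e^{-R}a'+(1-e^{-R})(w+a')+(a-a')=w+a-e^{-R}w .
\]

We call a pair $(R,J)$ \emph{admissible} if $J$ is an $\omega_R$-compatible almost complex structure on $X_R$ which agrees with $J_P$ on $P$, with $J_O$ on $O$, and with $J_0$ on
\[
]-\min\{R,S_0\},0[\,\times Y .
\]
For $R=0$ the last condition is void, and for $R>S_0$ nothing is required below the level $-S_0$. We denote by $\mathcal{M}(R,J)$ the space of $J$-holomorphic stable maps of genus zero in the class $A$ with one marked point, which is mapped to $q$. The image of such a map is connected, contains $q$, and meets $E$ because $A\cdot E_*=1$. Therefore, its non-constant components restrict to a crossing curve in any part of the neck where $J$ is cylindrical.

\begin{prop}
\label{confine}
If $(R,J)$ is admissible, then the image of every $u\in\mathcal{M}(R,J)$ is contained in $K$.
\end{prop}

\begin{proof}
We claim that the $\omega_R$-area of the part of $u$ which lies in $P\cup O$ is at most $a+2\delta$. If $R=0$, this holds because the total area is $a$.

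Let $R>0$ and let $\ell$ be the function which is associated to the restriction of $u$ to $]-\min\{R,S_0\},0[\,\times Y$. If $R\leq S_0$, this set is the whole open neck, and the first identity in (\ref{areas}) gives $e^s\ell(s)\geq e^{-R}w$. Since $\ell$ is non-decreasing, by letting $s$ tend to $-R$ we obtain $\ell\geq w$. If $R>S_0$, we have (\ref{threshold}). In both cases $\sup\ell>w-2\delta$. By the second identity in (\ref{areas}), the area of $u$ in $P\cup O$ does not exceed $w+a-e^s\ell(s)$, and the claim follows by letting $s$ tend to $0$.

Some non-constant component of $u$ passes through the center of $P$. By Lelong's inequality, the area of $u$ in $P$ is at least $a-\delta$. If the image of $u$ were not contained in $K$, it would meet $\partial K$, being connected, and the area of $u$ in $O$ would be at least $\hbar>3\delta$. Since $P$ and $O$ are disjoint, this contradicts the claim.
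\end{proof}

\section{The existence of closed orbits}
\label{orbits}

In this section we show that the spaces $\mathcal{M}(R,J)$ are not empty and we deduce the main result. We need the following known property of genus zero Gromov--Witten theory.

\begin{fact}
Let $X$ be a manifold, $q\in X$ and $A\in H_2(X;\Z)$. Let $(\omega_t,J_t)$, $t\in[0,1]$, be a smooth path of symplectic forms and compatible almost complex structures with $c_1(A)=2$. Let $\mathcal{M}_t$ be the space of $J_t$-holomorphic stable maps of genus zero in the class $A$ with one marked point mapped to $q$. Assume that the images of all the elements of all the $\mathcal{M}_t$ lie in one compact subset of $X$. Then $\mathcal{M}_t$, whose virtual dimension is zero, has a rational virtual count which does not depend on $t$. This count is zero if $\mathcal{M}_t$ is empty, and it is $\pm1$ if $\mathcal{M}_t$ consists of one embedded sphere which is cut out transversely.
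\end{fact}

See \cite{fo99,lt98,par16,ams21}. These works are written for closed manifolds. Under the above assumption the parametrized moduli space is compact by Gromov's theorem, and the constructions involve only maps which are close to its elements. Virtual counts in open manifolds are used in this way in \cite{mcl16}.

\begin{prop}
\label{nonempty}
The space $\mathcal{M}(R,J)$ is not empty for every admissible pair $(R,J)$.
\end{prop}

\begin{proof}
Choose a complex structure on $F$ which is compatible with its orientation and is the standard one in the coordinate $\zeta$ on $\{|\zeta|^2\leq a-\delta\}$. Its product with the standard structure of $\overline{B'}$ extends to an almost complex structure $J_*$ on $X$ such that $(0,J_*)$ is admissible.

Let $u\in\mathcal{M}(0,J_*)$ and let $v$ be a non-constant component of $u$ through $q$. Consider a connected component of $v^{-1}(F\times B')$ which contains a preimage of $q$. On it, the composition of $v$ with the projection to $B'$ is a proper holomorphic map which takes the value $0$. If this map were not constant, Lelong's inequality would give $v$ an area of at least $b>a$. Hence it is constant, and $v$ is a branched cover of $F\times\{0\}$. Since the total area is $a$, this cover has degree one and $u$ has no other non-constant components. By stability, it has no constant ones either. Thus $\mathcal{M}(0,J_*)$ consists only of the sphere $F\times\{0\}$. Near this sphere $J_*$ is integrable and the normal bundle is holomorphically trivial. So the sphere is regular and the evaluation map is transverse to $q$.

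It remains to join $(0,J_*)$ to $(R,J)$ through admissible pairs. For fixed $R$, any two admissible structures are joined by a path of admissible ones, which is obtained by interpolating the associated metrics and applying the pointwise polar decomposition. Moreover, there is an admissible pair $(0,J')$ with $J'=J_0$ near $Y$. Extending $J'$ by $J_0$ over the neck gives an admissible pair for every $R\geq0$, which depends smoothly on $R$. By concatenation we obtain the required path. By Proposition \ref{confine}, along this path all the curves stay in $K$. The virtual count of $\mathcal{M}(R,J)$ is therefore not zero.
\end{proof}

We can now prove our main result.

\begin{thm}
\label{main}
Let $(Y,\xi)$ be the link of an irreducible germ of a complex analytic set of dimension $n\geq2$ with at most an isolated singularity.
\begin{enumerate}
\item Every contact form for $\xi$ has a non-empty finite collection of closed Reeb orbits, possibly iterated, whose classes add up to zero in $H_1(Y;\Z)$.
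\item For every $\epsilon>0$ there is a contact form $\beta$ for $\xi$, all of whose closed orbits have period at least $1$, such that for every smooth positive function $f$ the form $f\beta$ has a closed orbit of period at most $(1+\epsilon)\max f$.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{link}, we may take $(Y,\xi)=(Y_T,\ker\alpha_0)$. Since changing the sign of a contact form only reverses its Reeb flow, it is enough to consider $\alpha=f\alpha_0$ with $f>0$. In the coordinate $\sigma=s-\log f$ on $\R\times Y$ we have $e^s\alpha_0=e^\sigma\alpha$. Fix an almost complex structure $J_\alpha$ which is cylindrical for $\alpha$ with respect to this coordinate, and set
\[
\sigma_0:=S_0+\delta+\log\max f .
\]
Then $\{\sigma\leq-\sigma_0\}\subset\{s\leq-S_0-\delta\}$. Given $S>0$, we choose $R$ so large that the set
\[
Z_S:=\{-\sigma_0-S\leq\sigma\leq-\sigma_0\}
\]
lies in the open neck of $X_R$. Since $Z_S$ is disjoint from $[-S_0,0]\times Y$, there is an admissible pair $(R,J)$ with $J=J_\alpha$ on $Z_S$. By Proposition \ref{nonempty}, there exists $u\in\mathcal{M}(R,J)$. Its restriction to the interior of $Z_S$ is a crossing curve of length $S$ for $(\alpha,J_\alpha)$.

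Let $\ell_\alpha(\sigma)$ be the function which is associated to this crossing curve, and let $\ell_0(s)$ be the one which is associated to the restriction of $u$ to $]-S_0,0[\,\times Y$. By (\ref{areas}) we have $e^s\ell_0(s)\leq w+a$, and hence $\ell_0\leq w+a$ because $\ell_0$ is non-decreasing. The area of $u$ between a level of $\sigma$ in $Z_S$ and a level $s\in\,]-S_0,0[$ is non-negative, so
\[
e^\sigma\ell_\alpha(\sigma)\leq e^s\ell_0(s)\leq e^s(w+a).
\]
By letting $\sigma$ tend to $-\sigma_0$ and $s$ tend to $-S_0$, and by using the fact that $\ell_\alpha$ is non-decreasing, we find
\[
\ell_\alpha\leq L:=e^\delta(w+a)\max f .
\]
This bound does not depend on $S$. By Lemma \ref{neck}, $\alpha$ has closed orbits $\gamma_1,\dots,\gamma_l$, with $l\geq1$, whose total period is at most $L$. Their total class $h\in H_1(Y;\Z)$ is the class of a slice of one of our curves.

Statement 2 follows by taking $\beta=\alpha_0/(w-\delta)$. Indeed, we have $\delta<a$, and we may choose $a$ at the beginning of Section \ref{capped} so small that $e^\delta(w+a)\leq(1+\epsilon)(w-\delta)$.

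In order to prove statement 1, we show that $h$ has finite order. A slice bounds the inner part of the curve, so $h$ belongs to the kernel of $H_1(Y;\Z)\rightarrow H_1(W;\Z)$. By Proposition \ref{link}, $W\setminus E$ deformation retracts onto $Y$. Hence this kernel is isomorphic to the cokernel of the homomorphism
\[
H_2(W;\Z)\longrightarrow H_2(W,W\setminus E;\Z)\cong H^{2n-2}(E;\Z)\cong\Z^r,
\]
which is given by the intersection numbers with $E_1,\dots,E_r$. By the negativity lemma, a linear combination of the $E_i$ which has degree zero on every curve in $E$ is trivial (see \cite[Lemma 3.39]{km98}; isolated singularities are algebraic by \cite{art69}). Therefore the above cokernel is finite. If $m$ is the order of $h$, the $m$-fold iterates of $\gamma_1,\dots,\gamma_l$ form the required collection.
\end{proof}

The link of a reducible isolated singularity is the disjoint union of the links of its irreducible components, and the link of a curve is a union of circles. Hence the Weinstein conjecture holds for the link of any isolated singularity.

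\section{Proof of Proposition \ref{periods}}
\label{proofperiods}

We first describe the Reeb flow of $\alpha_T$ in an adapted chart. Below, $O(1)$ denotes a quantity which is bounded on the complement of $E$ in the chart, and $o(1)$ denotes a quantity which tends to zero for $T\rightarrow+\infty$, uniformly on the part of $Y_T$ which lies in the chart.

\begin{lem}
\label{local}
In an adapted chart, the Reeb trajectories of $\alpha_T$ satisfy
\[
|\dot z|=o(1),\qquad\frac{d}{dt}\arg z_i\geq-o(1)\quad(1\leq i\leq k),\qquad
\frac{1}{2\pi}\sum_{i=1}^k w_i\,\frac{d}{dt}\arg z_i=1+o(1).
\]
\end{lem}

\begin{proof}
There are smooth real functions $h_i$ and $\psi$ such that
\[
\Phi=\sum_{i=1}^k w_i\log|z_i|^2+\kappa\sum_{i=1}^k|z_i|e^{h_i}+\psi .
\]
The logarithms are pluriharmonic, the first derivatives of $|z_i|$ are bounded, and $\partial^2|z_i|/\partial z_i\partial\bar z_i=1/(4|z_i|)$. Hence the complex Hessian $G=(\partial^2\Phi/\partial z_j\partial\bar z_l)$ has the form
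\begin{equation}
\label{hessian}
G=\mathrm{diag}(\Delta_1,\dots,\Delta_k,0,\dots,0)+O(1),\qquad\Delta_i=\frac{\kappa e^{h_i}}{4|z_i|},
\end{equation}
while
\[
\frac{\partial\Phi}{\partial\bar z_i}=\frac{w_i}{\bar z_i}+O(1)\quad(i\leq k),\qquad\frac{\partial\Phi}{\partial\bar z_j}=O(1)\quad(j>k).
\]
By (\ref{positive}), the inverse of $G$ is bounded.

Let $v=(v^1,\dots,v^n)$ be the solution of the linear system
\begin{equation}
\label{system}
\sum_{j=1}^n G_{j\bar l}\,v^j=\frac{\partial\Phi}{\partial\bar z_l},\qquad 1\leq l\leq n .
\end{equation}
The vector with components $w_i/(\Delta_i\bar z_i)$ for $i\leq k$ and $0$ for $i>k$ is bounded, and by (\ref{hessian}) it solves (\ref{system}) up to a bounded error. Since $G^{-1}$ is bounded, we deduce that $v=O(1)$. For $i\leq k$, the $i$-th equation in (\ref{system}) now reads $\Delta_iv^i=w_i/\bar z_i+O(1)$, that is
\begin{equation}
\label{speed}
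\frac{v^i}{z_i}=\nu_i+O(1),\qquad\mbox{where }\nu_i:=\frac{4w_ie^{-h_i}}{\kappa|z_i|}>0 .
\end{equation}

Let $H$ be the real vector field which is given by $\dot z=\sqrt{-1}\,v$. By (\ref{system}), the contraction of $dd^c\Phi$ with $H$ is $-d\Phi/(2\pi)$. Thus $H$ is tangent to $Y_T$ and spans the kernel of $d\alpha_T$. Setting $\nu=\sum_{i\leq k}w_i\nu_i$, we get from (\ref{speed})
\[
\alpha_T(H)=\frac{1}{2\pi}\,\re\sum_{j=1}^n\frac{\partial\Phi}{\partial z_j}\,v^j=\frac{\nu+O(1)}{2\pi}.
\]
The Reeb vector field is $H/\alpha_T(H)$, so its trajectories satisfy
\[
|\dot z|=\frac{O(1)}{\nu+O(1)},\qquad\frac{1}{2\pi}\,\frac{d}{dt}\arg z_i=\frac{\nu_i+O(1)}{\nu+O(1)} .
\]
On $Y_T$ we have $\min_{i\leq k}|z_i|=o(1)$. Hence $\nu$ tends uniformly to $+\infty$, and the three assertions follow.
\end{proof}

The estimate on the periods is now a consequence of the integrality of winding numbers.

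\begin{proof}[Proof of Proposition \ref{periods}]
Choose finitely many adapted charts such that the concentric polydiscs of half the size cover $E$. For large $T$ these smaller polydiscs also cover $Y_T$. Let $\gamma$ be a closed Reeb orbit of $\alpha_T$ of period $\tau$. We may assume that $\tau\leq w$. By the first assertion of Lemma \ref{local}, if $T$ is large then $\gamma$ is contained in one of the charts. Let $n_i\in\Z$ be the winding number of $z_i\circ\gamma$ about the origin, for $1\leq i\leq k$. By integrating the other two assertions of the lemma over one period, we obtain
\[
n_i\geq-o(1),\qquad\sum_{i=1}^k w_in_i=\tau\bigl(1+o(1)\bigr),
\]
with error terms which do not depend on $\gamma$. For large $T$, the first relation shows that the integers $n_i$ are non-negative, and the second one shows that they are not all zero. Since every $w_i$ is at least $w$, we conclude that $\tau(1+o(1))\geq w$. Hence $\tau\geq w-\delta$ when $T$ is large enough.
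\end{proof}

\end{document}
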